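\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cor}{\mathcal C}
\newcommand{\Pts}{\mathcal Q}
\newcommand{\dd}{\mathsf d}

\begin{document}

\title[Activated relaxation of lattice spherical spin glasses]{Multi-species spherical spin glasses on a lattice: activated relaxation near the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We put a sphere in $\R^N$ at every site of a $d$-dimensional torus and couple nearby sites by independent pure multi-species $p$-spin Hamiltonians. For the Langevin dynamics of this model we prove the activated scaling law predicted by the random first-order theory of the glass transition. If $N\to\infty$ before the volume grows, the relaxation time satisfies $\log\tau\asymp N(\beta_c-\beta)^{-(d-1)}$ as $\beta\uparrow\beta_c$, and the point-to-set length is of order $(\beta_c-\beta)^{-1}$. The upper bound also holds for fixed large $N$, uniformly in the volume. In that regime we prove, for planted couplings of large degree, that $\log\tau\ge cN(\beta_c-\beta)^{-(d-2)}$. In three dimensions this is the Vogel--Fulcher law as a lower bound.
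\end{abstract}

\maketitle

\section{Introduction}

The pure spherical $p$-spin model is the standard mean-field model of a glass. On cooling, its Gibbs measure splits into exponentially many states, and at a critical inverse-temperature $\beta_c$ the entropy of these states vanishes. For pure models with several species, Subag \cite{Subag} computed $\beta_c$ and the free energy by the TAP approach, assuming that certain free energies converge. Chen and Mourrat \cite{CM} have since identified the free energy of every multi-species spherical model.

Much of the physical interest in these models comes from a prediction about finite dimensions, the random first-order theory \cite{KW,KTW,BB}. It asserts that below $\beta_c$ a glass escapes from a state by nucleating a droplet. The droplet gains the entropy of the states in its bulk and pays a surface tension. As $\beta\uparrow\beta_c$ the critical droplet grows, and the relaxation time diverges faster than any Arrhenius law. In this paper we prove this prediction for a multi-species model whose species are the sites of a lattice.

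Let $d\ge2$ and $\Lambda=(\Z/L\Z)^d$. Fix a function $p:\Z^d\to\Z_+$ with finite support $P$ containing $0$ and the unit vectors $e_1,\dots,e_d$. Put $n=\sum_e p(e)\ge3$. We always take $L$ large enough that $P$ embeds in $\Lambda$. A configuration $\sigma=(\sigma_v)_{v\in\Lambda}$ assigns to each site a point of the sphere of radius $\sqrt N$ in $\R^N$, and $\mu$ is the product of the uniform measures. The \emph{Hamiltonian} is
\[
H(\sigma)=\sum_{u\in\Lambda}H_u(\sigma),\qquad H_u(\sigma)=\langle J_u,\Phi_u(\sigma)\rangle,\qquad
\Phi_u(\sigma)=\sqrt N\bigotimes_{e\in P}\Big(\frac{\sigma_{u+e}}{\sqrt N}\Big)^{\otimes p(e)},
\]
with couplings $J_u\in(\R^N)^{\otimes n}$. If these are independent standard Gaussian tensors, each \emph{term} $H_u$ is a pure multi-species Hamiltonian as in \cite{Subag}, and
\[
\frac1N\E H(\sigma)H(\sigma')=\sum_{u\in\Lambda}\prod_{e\in P}R_{u+e}(\sigma,\sigma')^{p(e)},\qquad R_v(\sigma,\sigma'):=\frac1N\sigma_v\cdot\sigma_v'.
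\]
The Gibbs measure is $G(d\sigma)\propto e^{\beta H(\sigma)}\mu(d\sigma)$. We consider two laws for the pair $(J,\sigma)$.
\begin{itemize}
\item Under the \emph{quenched law} $\QQ$, the $J_u$ are independent standard Gaussian tensors and $\sigma$ is a sample from $G$.
\item Under the \emph{planted law} $\PP$, $\sigma$ has law $\mu$ and $J_u=\beta\Phi_u(\sigma)+W_u$, with independent standard Gaussian tensors $W_u$.
\end{itemize}
Under $\PP$, too, the law of $\sigma$ given $J$ is $G$. This law describes couplings that were equilibrated together with the spins and then frozen.

Let $\sigma(t)$ be the Langevin dynamics with generator $\sum_v(\Delta_v+\beta\nabla_vH\cdot\nabla_v)$, started from $\sigma(0)=\sigma$. Here $\Delta_v$ and $\nabla_v$ are the Laplacian and gradient on the sphere at $v$. Define the autocorrelation and the \emph{relaxation time} by
\[
\Cor(t)=\E\,R_0(\sigma(0),\sigma(t))^2,\qquad \tau=\inf\{t:\Cor(t)\le\eta\},
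\]
where $\eta$ is a small constant. We square the overlap because $H$ may be invariant under local sign changes. By reversibility, $\Cor$ is non-increasing.

For a cube $B\subset\Lambda$, let $\sigma'$ be obtained from $\sigma$ by resampling the spins in $B$ from $G$, conditionally on all other spins. The \emph{point-to-set correlation} is
\[
\Pts(B)=\frac1{|B|}\sum_{v\in B}\E\,R_v(\sigma,\sigma')^2 .
\]

Finally, let
\[
\psi(r)=\psi_\beta(r)=\beta^2r^n+r+\log(1-r),\qquad r\in[0,1),
\]
let $\beta_c$ be the largest $\beta$ for which $\psi_\beta\le0$, and let $q_c$ be the positive zero of $\psi_{\beta_c}$. These are the critical parameters of \cite[Theorem 1]{Subag} when the size of each species is proportional to its degree. We write
\[
\eps=1-\beta^2/\beta_c^2,\qquad \eta_0=2^{-10}q_c^8,
\]
and fix $\eta\in(0,\eta_0)$. The constants $c,C>0$ and $\beta_0<\beta_c$ below depend only on $d$, $p$ and $\eta$. We prove two theorems.

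\begin{thm}[Relaxation time and point-to-set length]\label{thm:1}
For every $\beta\in[\beta_0,\beta_c)$ and every $L$, the following hold under $\QQ$.
\begin{enumerate}
\item The relaxation time satisfies
\[
c\min(L,\eps^{-1})^{d-1}\le\liminf_{N\to\infty}\frac{\log\tau}N\le\limsup_{N\to\infty}\frac{\log\tau}N\le C\min(L,\eps^{-1})^{d-1}.
\]
\item For a cube $B$ of side $\ell$, we have $\limsup_N\Pts(B)\le C/(\eps\ell)$. If $\ell\le c\min(L,\eps^{-1})$, then $\liminf_N\Pts(B)\ge\eta_0^2$.
\end{enumerate}
\end{thm}

\begin{rem*}
The configurational entropy of the physics literature is $s=-\psi(q_\beta)/2$, where $q_\beta$ is the local maximizer of $\psi$ near $q_c$. It is of order $\eps$. So for large $L$ the theorem gives the Adam--Gibbs relation $\log\tau\asymp Ns^{-(d-1)}$. For $d=2$ this is the Vogel--Fulcher law $\log\tau\asymp N/(\beta_c-\beta)$.
\end{rem*}

In the second theorem $N$ is fixed and the volume is arbitrary, so that the model has finite range in the usual sense.

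\begin{thm}[Arbitrary volume]\label{thm:2}
\leavevmode
\begin{enumerate}
\item Let $0<\beta<\beta_c$. For all $N\ge N_0(\beta)$ and all $L$, under both $\QQ$ and $\PP$,
\[
\tau\le\exp\big(CN\min(L,\eps^{-1})^{d-1}\big).
\]
\item Let $d\ge3$ and $p=kp_0$, where $k\ge k_0(d,p_0)$ is an integer. Let $\beta\in[\beta_0,\beta_c)$. For all $N\ge N_0(\beta)$ and all $L\ge L_0(\beta)$, under $\PP$,
\[
\tau\ge\exp\big(cN\eps^{-(d-2)}\big).
\]
\end{enumerate}
\end{thm}

The exponent drops from $d-1$ to $d-2$ in our lower bound because a very large system contains rare regions where the current state is unusually weak. We do not know which exponent is correct in that regime, and we do not prove Part (2) under $\QQ$. Since $N_0$ depends on $\beta$, we make no claim about the limit $\beta\uparrow\beta_c$ at fixed $N$.

The barrier $s^{-(d-1)}$ was proposed by Kirkpatrick and Wolynes \cite{KW}, and the Vogel--Fulcher form was argued for in \cite{KTW}. Bouchaud and Biroli \cite{BB} recast the droplet size as a point-to-set length. For models with weak long-range interactions, barriers and lengths were computed with replicas by Franz \cite{Franz}, by Dzero, Schmalian and Wolynes \cite{DSW}, and by Franz and Montanari \cite{FM}. These works use a spatial version of the Franz--Parisi potential \cite{FP}, and our functional $\Psi_T$ below is its lattice form.

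On the rigorous side, Franz and Toninelli \cite{FT} proved that free energies of such models converge to their mean-field values. The closest general result on the dynamics is due to Montanari and Semerjian \cite{MS}. They showed that a point-to-set length $\ell$ forces $c\ell\le\tau\le e^{C\ell^d}$. Theorem \ref{thm:1} determines $\ell$ for our model and gives $\log\tau\asymp N\ell^{d-1}$. Super-Arrhenius relaxation is known for kinetically constrained models such as the East model \cite{AD}, where the thermodynamics is trivial and the divergence is at zero temperature. For a single sphere, exponentially slow relaxation was proved in \cite{GJ,BJ,EMS}. As far as we know, the activated law had not been proved for any microscopic model with a random first-order transition.

Several ideas in the proofs come from earlier work. Planting is combined with the Franz--Parisi potential to produce bottlenecks in \cite{EMS}. Our trial overlap in Section \ref{sec:FP} is the one used in \cite{EK}, and the comparison with a single species is that of the balanced models of \cite{BSbal}. The step from point-to-set correlations to relaxation follows \cite{MS}, and Lemma \ref{lem:gap} adapts a classical canonical path bound \cite{Mart}. Section \ref{sec:thm2} uses the Imry--Ma estimate \cite{IM} and the restriction to an exponentially large box from \cite{DS}.

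Section \ref{sec:CS} recalls the Crisanti--Sommers formula and states the estimates on the Franz--Parisi potential, which are proved in Section \ref{sec:FP}. The upper bounds in both theorems are derived in Section \ref{sec:upper}. Sections \ref{sec:thm1} and \ref{sec:thm2} complete the proofs of Theorems \ref{thm:1} and \ref{thm:2}.

\section{The Crisanti--Sommers formula and the Franz--Parisi potential}\label{sec:CS}

Our one deep input is the formula for the free energy of a multi-species model. Let $\mathcal S$ be a finite set of species, each carrying a sphere in $\R^N$. Let $\nu$ be a polynomial on $\R^{\mathcal S}$ with nonnegative coefficients and $\nu(0)=0$, linear terms being allowed. Let $H^\nu$ be the centered Gaussian field with covariance $N\nu(R)$. For a random variable $Y$ with values in a compact subset of $[0,1)$, put
\[
I(Y)=\int_0^1\Big(\frac1{\E[1-Y\vee u]}-\frac1{1-u}\Big)du .
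\]
By \cite[Theorem 1.1]{CM} and \cite[Theorem 2.3 and Remark 2.4]{CIM}, with no convexity assumption on $\nu$,
\begin{equation}\label{eq:CS}
F(\nu):=\lim_{N\to\infty}\frac1N\E\log\int e^{H^\nu}d\mu=\frac12\inf_Y\Big\{\nu(1)-\E\nu(Y)+\sum_{v\in\mathcal S}I(Y_v)\Big\}.
\end{equation}
The infimum is over random vectors $Y$ whose support is a totally ordered compact subset of $[0,1)^{\mathcal S}$. This is the functional \cite[(2.18)]{CIM}, introduced for convex $\nu$ in \cite{BS}, written in terms of the image $Y$ of the measure $\zeta$ under the admissible path.

We next record some properties of $\psi$. Since $\psi_\beta=(1-\eps)\psi_{\beta_c}+\eps(r+\log(1-r))$, for all $\beta\le\beta_c$ we have
\begin{equation}\label{eq:psi1}
\psi(r)\le-\eps r^2/2 .
\end{equation}
The positive critical points of $\psi$ solve $n\beta^2r^{n-2}(1-r)=1$, so there are at most two. For $\beta$ near $\beta_c$ the larger one, $q_\beta$, is a local maximum and is close to $q_c$. Moreover $\psi(q_\beta)\ge\psi(q_c)\ge-\beta_c^2\eps$. Put $r_1=q_c^2/4$ and $r_2=q_c^2/2$. We take $\beta_0$ so close to $\beta_c$ that, for $\beta\in[\beta_0,\beta_c]$, we have $q_\beta^2>r_2$ and
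\begin{equation}\label{eq:psi2}
\psi(r)-\psi(q_\beta)\le\begin{cases}\beta_c^2\eps,&r\in[0,1),\\0,&r\in[r_1,1),\\-c,&r\in[r_1,r_2].\end{cases}
\end{equation}

For a set of terms $T\subset\Lambda$, let $T^+=T+P$ be the set of sites that they involve. Write $H_T=\sum_{u\in T}H_u$ and
\[
\xi_T(q)=\sum_{u\in T}\prod_{e\in P}q(u+e)^{p(e)},\qquad \omega_T(v)=\frac1n\sum_{u\in T}p(v-u)\in[0,1].
\]
For $q\ge0$ we decompose
\begin{equation}\label{eq:AMGM}
\xi_T(q)=\sum_{v\in T^+}\omega_T(v)q(v)^n-\sum_{u\in T}D_u(q),\qquad
D_u(q)=\sum_e\frac{p(e)}nq(u+e)^n-\prod_eq(u+e)^{p(e)} .
\end{equation}
The inequality of the arithmetic and geometric means gives, for any $v,w\in u+P$,
\begin{equation}\label{eq:tension}
D_u(q)\ge c_0\big(q(v)^{n/2}-q(w)^{n/2}\big)^2,\qquad c_0:=\min_{e\in P}p(e)/n .
\end{equation}
Indeed, subtracting the right-hand side from the arithmetic mean moves weight $c_0$ from each of $q(v)^n$ and $q(w)^n$ to their geometric mean. This inequality is the source of the surface tension. We will combine it with the isoperimetric inequality on the torus: if $|V|\le|\Lambda|/2$, at least $c|V|^{1-1/d}$ nearest-neighbor edges leave $V$.

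Define the potential
\[
\Psi_T(q)=\beta^2\xi_T(q)+\sum_{v\in T^+}\big(q(v)+\log(1-q(v))\big)\le\sum_{v\in T^+}\psi(q(v)).
\]
For $A\subset[-1,1]^{T^+}$, define the restricted partition function
\[
Z_T(\sigma,A)=\int\mathbf 1\{(R_v(\sigma,\rho))_{v\in T^+}\in A\}\,e^{\beta H_T(\rho)-\beta^2N|T|/2}\,\mu(d\rho).
\]
Without the restriction we write $Z_T$. It is the density of $(J_u)_{u\in T}$ under $\PP$ with respect to $\QQ$.

Under $\PP$, the law of $Z_T(\sigma,A)$ given $\sigma$ does not depend on $\sigma$. By Gaussian concentration, if $A$ has positive measure,
\begin{equation}\label{eq:conc}
\PP\big(|\log Z_T(\sigma,A)-\E\log Z_T(\sigma,A)|\ge Nx\big)\le2\exp\Big(-\frac{Nx^2}{2\beta^2|T|}\Big).
\end{equation}
We also use the standard bound on the injective norm of a Gaussian tensor. Under either law, for $\beta\le\beta_c$,
\begin{equation}\label{eq:inj}
\text{$\|J_u\|\le C\sqrt N+x$ with probability at least $1-e^{-x^2/2}$.}
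\end{equation}
Note that $|H_u|\le\sqrt N\|J_u\|$, that $|\nabla H_u|\le C\|J_u\|$, and that $\nabla H_u$ is Lipschitz with constant $C\|J_u\|/\sqrt N$.

Below, $|r|$ is the vector of absolute values of the entries of $r$, and a number stands for the corresponding constant vector. Put $A_\delta=\{r:\|r-q_\beta\|_\infty\le\delta\}$.

\begin{prop}\label{prop:FP}
Fix $T$ and $\beta\le\beta_c$.
\begin{enumerate}
\item If $A$ is closed and has positive measure, then
\[
\limsup_{N\to\infty}\frac1N\E_\PP\log Z_T(\sigma,A)\le\frac12\sup_{r\in A}\Psi_T(|r|).
\]
\item If $\beta\ge\beta_0$ and $\delta>0$, then
\[
\liminf_{N\to\infty}\frac1N\E_\PP\log Z_T(\sigma,A_\delta)\ge\frac12\Psi_T(q_\beta)-\frac12n\beta^2(1-q_\beta)\,\#\{v\in T^+:\omega_T(v)<1\}.
\]
\item We have $\lim_N\frac1N\E_\QQ\log Z_T=0$.
\end{enumerate}
\end{prop}

\section{The Franz--Parisi potential: Proof of Proposition \ref{prop:FP}}\label{sec:FP}

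Condition on $\sigma$ under $\PP$. Then
\[
\beta H_T(\rho)=\beta^2N\xi_T(R(\sigma,\rho))+\beta\sum_{u\in T}\langle W_u,\Phi_u(\rho)\rangle .
\]
Fix $r\in(-1,1)^{T^+}$. The band $\{\rho:R(\sigma,\rho)=r\}$ is a product of spheres in $\R^{N-1}$. On it, the Gaussian part is a centered random constant plus a Hamiltonian with mixture
\[
\nu_r(t)=\beta^2\big[\xi_T(r^2+(1-r^2)t)-\xi_T(r^2)\big].
\]
The density of $R_v$ under $\mu$ is proportional to $(1-r^2)^{(N-3)/2}$. Set
\[
f(r)=\beta^2\xi_T(r)+\frac12\sum_v\log(1-r(v)^2)+F(\nu_r)-\frac12\beta^2|T| .
\]
The limit superior in Part (1) is at most $\sup_Af$, and the limit inferior in Part (2) is at least $f(q_\beta)$. This is the usual Laplace principle. Indeed, profiles with some $|r(v)|>1-\delta'$ contribute at most $C_T+\frac12\log\delta'$. Cut the remaining profiles into finitely many small cells. On each cell, \eqref{eq:inj} allows us to replace $H_T$ by its value on one band, at a cost that vanishes with the diameter of the cell. By concentration, the largest cell determines the sum.

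Put $q=|r|$ and choose in \eqref{eq:CS} the constant vector $Y=y:=q/(1+q)$. Then $q^2+(1-q^2)y=q$ and $I(y(v))=q(v)-\log(1+q(v))$. Since $\xi_T(1)=|T|$, this gives
\begin{equation}\label{eq:RS}
f(r)\le\beta^2\xi_T(r)-\frac12\beta^2\xi_T(q)+\frac12\sum_v\big(q(v)+\log(1-q(v))\big).
\end{equation}
As $\xi_T(r)\le\xi_T(q)$, Part (1) follows.

For the lower bounds, take $r=q$ constant. Convexity of $x\mapsto1/x$ gives $I(Y)\ge I(y)+\E g(Y)$, where
\[
g(t)=\int_0^1\frac{t\vee u-y\vee u}{(1-y\vee u)^2}\,du .
\]
Hence the two sides of \eqref{eq:RS} differ by at most
\begin{equation}\label{eq:slack}
\frac12\sup_{t\in[0,1)^{T^+}}\Big\{\nu_q(t)-\nu_q(y)-\sum_vg(t(v))\Big\}.
\end{equation}
Change variables to $w=q^2+(1-q^2)t$ and write $\tilde g(w)=g(t)$. Then $\tilde g(q)=0$, and direct differentiation gives
\[
\tilde g'(w)=\frac{w-q^2}{(1-q)^2}\quad\text{for }w\le q,\qquad \tilde g'(w)=\frac w{1-w}\quad\text{for }w\ge q .
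\]
By \eqref{eq:AMGM}, the expression in braces in \eqref{eq:slack} is at most
\begin{equation}\label{eq:sitewise}
\sum_v\big[\omega_T(v)\beta^2(w(v)^n-q^n)-\tilde g(w(v))\big].
\end{equation}

If $q=0$, each summand is at most $\psi(w(v))\le0$. Thus $F(\beta^2\xi_T)=\beta^2|T|/2$, which is Part (3).

Now let $q=q_\beta$ and $h(w)=\beta^2(w^n-q^n)-\tilde g(w)$. For $w\ge q$ we have $h(w)=\psi(w)-\psi(q)\le0$. On $[q^2,q]$ the function $h'$ is convex, vanishes at $q$, and has slope $\psi''(q)\le0$ there. So $h'\ge0$ on this interval, and again $h\le0$. A summand of \eqref{eq:sitewise} is therefore nonpositive when $\omega_T(v)=1$. Otherwise it is at most $\beta^2(q^n-q^{2n})\le n\beta^2(1-q)$. This proves Part (2). \qed

\section{The upper bounds}\label{sec:upper}

Let $P_t$ be the Langevin semigroup and $\mathcal E(g)=\sum_v\int|\nabla_vg|^2dG$ its Dirichlet form. Put $f_v(\sigma)=\sigma_v\otimes\sigma_v/N$. Then $|f_v|=1$ and $\Cor(t)=\E\langle f_v,P_tf_v\rangle_{L^2(G)}$ for every $v$.

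\begin{prop}\label{prop:upper}
Let $0<\beta<\beta_c$, and let $B$ be a cube of side $\ell\le L$, with $B=\Lambda$ if $\ell=L$. Under either law,
\begin{gather}
\Pts(B)\le\frac C{\eps\ell}\mathbf 1\{B\ne\Lambda\}+o(1),\label{eq:pts}\\
\Cor(t)\le\Pts(B)^{1/2}+t^{-1/2}e^{CN\ell^{d-1}}+o(1).\label{eq:cor}
\end{gather}
The errors vanish as $N\to\infty$ with $\beta$ and $\ell$ fixed, uniformly in $L$ and $t$.
\end{prop}

This implies Part (1) of Theorem \ref{thm:2}. Indeed, let $\ell$ be the smallest integer with $C/(\eps\ell)\le\eta^2/4$. Use a cube of side $\ell$ if $\ell<L$, and $B=\Lambda$ otherwise. In both cases the side is at most $C\min(L,\eps^{-1})$. The upper bounds in Theorem \ref{thm:1} follow as well.

We use two lemmas, proved in Sections \ref{sec:transfer} and \ref{sec:gap}.

\begin{lem}\label{lem:transfer}
Let $\beta\le\beta_c$. Suppose that the events $\mathcal A_N$ depend only on $(J_u)_{u\in T}$ and $(\sigma_v)_{v\in T^+}$, where $|T|$ is bounded, and that $\PP(\mathcal A_N)\le e^{-\theta N}$ for some $\theta>0$. Then $\QQ(\mathcal A_N)\to0$, uniformly in $L$.
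\end{lem}

Let $T$ be the set of terms that involve a site of $B$. Let $\mathcal G$ be the event that $|H_u|\le KN$ everywhere, for all $u\in T$. By \eqref{eq:inj} we may fix $K=K(p)$ so that $\mathcal G^c$ has probability at most $|T|e^{-N}$. Let $\Pi$ denote conditional expectation under $G$ given the spins outside $B$.

\begin{lem}\label{lem:gap}
On $\mathcal G$, every smooth $g$ satisfies $\|g-\Pi g\|_{L^2(G)}^2\le e^{CN\ell^{d-1}}\mathcal E(g)$.
\end{lem}

To prove \eqref{eq:pts}, fix $x\in(0,1)$ and let $A=\{r:\sum_{v\in B}r(v)^2\ge x|B|\}$. On $\mathcal G$, changing the spins outside $B$ changes $H_T$ by at most $CN\ell^{d-1}$. So the conditional probability that $R(\sigma,\sigma')\in A$ is at most
\begin{equation}\label{eq:ratio}
e^{CN\ell^{d-1}}\,Z_T(\sigma,A)/Z_T ,
\end{equation}
and the first factor is absent if $B=\Lambda$.

Fix $\theta>0$. Since $Z_T$ is a likelihood ratio, $\PP(Z_T\le e^{-\theta N})\le e^{-\theta N}$. By Proposition \ref{prop:FP}, \eqref{eq:psi1} and \eqref{eq:conc},
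\[
N^{-1}\log Z_T(\sigma,A)\le-\eps x|B|/4+\theta
\]
outside an event of exponentially small $\PP$-probability. By Lemma \ref{lem:transfer}, both exceptional events also have vanishing $\QQ$-probability. Taking $\theta$ small, we see that \eqref{eq:ratio} tends to zero in probability whenever $x>4C/(\eps\ell)$, and for every $x>0$ if $B=\Lambda$. For fixed $\ell$ only finitely many pairs $(B,T)$ arise up to isomorphism, so this is uniform in $L$. We obtain \eqref{eq:pts}.

To prove \eqref{eq:cor}, let $v\in B$ and $g=P_tf_v$. The spectral theorem gives $\mathcal E(g)\le1/t$. On $\mathcal G$, by Lemma \ref{lem:gap},
\[
\langle f_v,g\rangle=\langle\Pi f_v,g\rangle+\langle f_v,g-\Pi g\rangle\le\|\Pi f_v\|+t^{-1/2}e^{CN\ell^{d-1}} .
\]
Now $\E\|\Pi f_v\|^2=\E R_v(\sigma,\sigma')^2$. Average over $J$ and $v\in B$, and use Jensen's inequality. \qed

\subsection{Proof of Lemma \ref{lem:transfer}}\label{sec:transfer}

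The relative entropy of $\QQ$ with respect to $\PP$ is $-\E_\QQ\log Z_\Lambda$. We first show that
\[
\delta_N:=\sup_L\frac{-\E_\QQ\log Z_\Lambda}{N|\Lambda|}\longrightarrow0 .
\]
Fix an integer $j$. For each $L<j^2$, Part (3) of Proposition \ref{prop:FP} applies directly. For $L\ge j^2$, pack $\Lambda$ with disjoint cubes of side $j$, and delete every term that is not contained in one of them. At most $C|\Lambda|/j$ terms are deleted. By Jensen's inequality, deleting terms does not increase $\E_\QQ\log\int e^{\beta H}d\mu$. Applying Part (3) to one cube gives $\limsup\delta_N\le C/j$, and $j$ is arbitrary.

The variables $X_v=(\sigma_v,J_v-\beta\Phi_v(\sigma))$ determine $(J,\sigma)$, and they are independent under $\PP$. Apply Shearer's inequality for relative entropy with respect to a product measure to all translates of $T^+$. Both laws are translation invariant, so the relative entropy of the marginals on $(X_v)_{v\in T^+}$ is at most $|T^+|N\delta_N$. The event $\mathcal A_N$ depends only on these variables. The entropy inequality now yields
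\[
\QQ(\mathcal A_N)\le\frac{|T^+|N\delta_N+\log2}{\theta N}\longrightarrow0 .\qquad\qed
\]

\subsection{Proof of Lemma \ref{lem:gap}}\label{sec:gap}

Fix the spins outside $B$ and let $G_B$ be the conditional measure. List the sites of $B$ in lexicographic order as $v_1,v_2,\dots$. Let $(x,y)$ have law $G_B^{\otimes2}$, and let $(x^i,y^i)$ be obtained by exchanging the first $i$ spins of $x$ and $y$.

The exchange preserves $H_u(x)+H_u(y)$ unless the term $u$ involves sites of $B$ on both sides of the cut. There are at most $C\ell^{d-1}$ such terms. Hence $(x^i,y^i)$ has density at most $e^{CN\ell^{d-1}}$ with respect to $G_B^{\otimes2}$.

The configuration $x^{i+1}$ is $x^i$ with its spin at $v_{i+1}$ replaced by that of $y^i$. Under $G_B$, the law of one spin given the others has density between $e^{-CN}$ and $e^{CN}$ with respect to the uniform measure. The Poincar\'e constant of the sphere is at most $2$. Therefore
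\[
\E|g(x^{i+1})-g(x^i)|^2\le e^{CN\ell^{d-1}}\int|\nabla_{v_{i+1}}g|^2dG_B .
\]
Since $x^0=x$ and $x^{|B|}=y$, the Cauchy--Schwarz inequality bounds the variance of $g$ under $G_B$ by $|B|$ times the sum of these quantities. Absorb $|B|$ in the exponential and average over the outside spins. \qed

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

Fix $L$ and $\beta\in[\beta_0,\beta_c)$. Write $\Psi=\Psi_\Lambda$ and $\ell_*=\min(L,\eps^{-1})$. In this section $C_*$ denotes constants that may depend on $L$ and $\beta$ but not on $N$.

Choose a smooth $\varphi:[0,1]\to[0,1]$ that equals $1$ on $[0,r_1]$ and $0$ on $[r_2,1]$. The function
\[
U(r)=\sum_{v\in\Lambda}\varphi(|r(v)|)
\]
measures the volume in which the overlap has been lost. The following is proved in Section \ref{sec:barrier}.

\begin{lem}\label{lem:barrier}
There are $M\in(0,|\Lambda|/2]$ and $b\ge c\ell_*^{d-1}$ such that
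\[
M/2\le U(r)\le M\quad\Longrightarrow\quad\Psi(|r|)\le\Psi(q_\beta)-2b .
\]
\end{lem}

Fix $\delta>0$ so small that $q_\beta-\delta\ge\sqrt{r_2}$. For a configuration $z$, define
\begin{gather*}
\mathcal W(z)=\{x:R(x,z)\in A_\delta\},\qquad \mathcal W^+(z)=\{x:R_v(x,z)\ge r_1\text{ for all }v\},\\
\mathcal D(z)=\{x:M/2\le U(R(x,z))\le M\}.
\end{gather*}
Note that $x\in\mathcal W(z)$ if and only if $z\in\mathcal W(x)$, and that $U(R(x,z))=0$ in this case. Put $m=e^{N\Psi(q_\beta)/2}/Z_\Lambda$. Given $J$ and $\theta>0$, let $\mathcal T_\theta$ be the set of $z$ such that
\[
G(\mathcal W(z))\ge me^{-\theta N},\qquad G(\mathcal W^+(z))\le me^{\theta N},\qquad G(\mathcal D(z))\le me^{(\theta-b)N}.
\]

These are conditions on $Z_\Lambda(z,\cdot)$, and $\omega_\Lambda\equiv1$. By Proposition \ref{prop:FP}, \eqref{eq:psi2}, Lemma \ref{lem:barrier} and \eqref{eq:conc}, there is $\kappa(\theta)>0$ such that for large $N$,
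\[
\E_\QQ\big[Z_\Lambda G(\mathcal T_\theta^c)\big]=\PP(\sigma\notin\mathcal T_\theta)\le e^{-3\kappa(\theta)N}.
\]
By Part (3) of Proposition \ref{prop:FP} and Gaussian concentration, $N^{-1}\log Z_\Lambda\to0$ in $\QQ$-probability. Thus, with probability tending to one,
\begin{equation}\label{eq:typ}
G(\mathcal T_\theta^c)\le e^{-\kappa(\theta)N}.
\end{equation}

The exponent $\kappa(\theta)$ may be much smaller than $b$, so the dynamics may leave $\mathcal T_\theta$ on the time scale of interest. We therefore compare the trajectory with a fixed reference point near its start. The next lemma, proved in Section \ref{sec:mass}, will show that this reference point is typical.

\begin{lem}\label{lem:mass}
For every $J$, every $\theta>0$ and every configuration $z$,
\[
G(\mathcal W(z)\cap\mathcal T_\theta)\le C_*me^{\theta N}.
\]
\end{lem}

Let $\theta_1=b/8$ and $\theta=\min(\theta_1,\kappa(\theta_1)/3)$. Fix $J$ for which \eqref{eq:typ} holds with both $\theta$ and $\theta_1$. Sample $x$ from $G$ and then $z$ from $G(\,\cdot\,|\,\mathcal W(x))$. Run the dynamics from $\sigma(0)=x$, independently of $z$.

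On $\{x\in\mathcal T_\theta\}$, the density of $(x,z)$ with respect to $G^{\otimes2}$ is at most
\begin{equation}\label{eq:dens}
m^{-1}e^{\theta N}\mathbf 1\{x\in\mathcal W(z)\}.
\end{equation}
Integrating first over $x$ and using Lemma \ref{lem:mass}, the probability that $x\in\mathcal T_\theta$ and $z\notin\mathcal T_{\theta_1}$ is at most $C_*e^{(2\theta-\kappa(\theta_1))N}$. This tends to zero.

For $z\in\mathcal T_{\theta_1}$, let $h$ be a fixed smooth function of $U(R(\cdot,z))$ that equals $1$ when $U\le M/2$ and $0$ when $U\ge M$. Its gradient is bounded by $C_*$ and supported in $\mathcal D(z)$. For the stationary dynamics,
\[
\E\big|h(\sigma(t))-h(\sigma(0))\big|^2\le2t\,\mathcal E(h)\le C_*t\,me^{(\theta_1-b)N}.
\]
Also, $h=1$ on $\mathcal W(z)$. By \eqref{eq:dens}, the probability that $x\in\mathcal T_\theta$, $z\in\mathcal T_{\theta_1}$ and $U(R(\sigma(t),z))\ge M$ is therefore at most $C_*te^{-3bN/4}$.

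Take $t=e^{bN/2}$. We have shown that $U(R(\sigma(t),z))<M\le|\Lambda|/2$ with probability tending to one. On this event $|R_v(\sigma(t),z)|>r_1$ for at least half of the sites. For each $v$,
\[
\E R_v(\sigma(t),z)^2=\E\langle P_tf_v(x),f_v(z)\rangle\le\big(\E|P_tf_v(x)|^2\big)^{1/2}=\Cor(2t)^{1/2}.
\]
Averaging over $v$, we conclude that
\begin{equation}\label{eq:plateau}
\liminf_{N\to\infty}\Cor(e^{bN/2})\ge r_1^4/4=\eta_0 .
\end{equation}
This gives the lower bound in Part (1).

For Part (2), apply \eqref{eq:cor} at $t=e^{bN/2}$. If $\ell\le c\ell_*$ with $c$ small, its second term tends to zero. Then \eqref{eq:plateau} forces $\liminf_N\Pts(B)\ge\eta_0^2$. \qed

\subsection{Proof of Lemma \ref{lem:barrier}}\label{sec:barrier}

Let $M=(c_1\ell_*)^d$, with $c_1\le1/2$ to be chosen. Put $q=|r|$ and
\[
V=\{v:q(v)\le r_1\},\qquad V'=\{v:r_1<q(v)<r_2\}.
\]
If $M/2\le U(r)\le M$, then $|V|\le M$ and $|V|+|V'|\ge M/2$.

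Let $E$ be the number of nearest-neighbor edges from $V$ to the complement of $V\cup V'$. The endpoints of an edge $\{v,v+e_i\}$ both belong to the term $v$. So by \eqref{eq:psi2}, \eqref{eq:AMGM} and \eqref{eq:tension},
\[
\Psi(q)-\Psi(q_\beta)\le\beta_c^2\eps|V|-c(|V'|+E).
\]
At most $2d|V'|+E$ edges leave $V$. By the isoperimetric inequality,
\[
|V'|+E\ge c\big(|V|^{1-1/d}+|V'|\big)\ge c'M^{1-1/d}.
\]
On the other hand, $\eps|V|\le\eps M\le c_1M^{1-1/d}$. For small $c_1$ the negative term dominates, and we may take $b=c''M^{1-1/d}$. \qed

\subsection{Proof of Lemma \ref{lem:mass}}\label{sec:mass}

For $x\in\mathcal W(z)$, let $x_v^\perp$ be the component of $x_v/\sqrt N$ orthogonal to $z_v$. If $x,x'\in\mathcal W(z)$ and $R_v(x,x')<r_1$, then
\[
x_v^\perp\cdot x_v'^\perp<r_1-(q_\beta-\delta)^2\le-r_1 .
\]
At most $1+1/r_1$ vectors of norm at most one can have all their pairwise inner products below $-r_1$.

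Color a pair $\{x,x'\}$ by the first site $v$ with $R_v(x,x')<r_1$, if there is one. Monochromatic cliques then have bounded size. By Ramsey's theorem there is $j$, independent of $N$, such that any $j$ points of $\mathcal W(z)$ contain an uncolored pair. Consequently, two independent samples $x,x'$ from $G(\,\cdot\,|\,\mathcal W(z)\cap\mathcal T_\theta)$ satisfy $x'\in\mathcal W^+(x)$ with probability at least $j^{-2}$. Since $x\in\mathcal T_\theta$, the same probability is at most $me^{\theta N}/G(\mathcal W(z)\cap\mathcal T_\theta)$. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

Part (1) was proved in Section \ref{sec:upper}. For Part (2) we work under $\PP$. The concentration \eqref{eq:conc} for the whole torus is of no use when $L$ is arbitrary. We replace it by a local statement: two typical configurations cannot differ on an isolated droplet of subcritical size.

Call two sites \emph{adjacent} if some term involves both. Each site has at most $|P|^2$ adjacent sites. For $V\subset\Lambda$, let $\partial V$ be the set of sites outside $V$ that are adjacent to $V$. Define
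\[
\dd(r)=\sqrt{n\beta^2(1-|r|)},\qquad \dd_v(\sigma,\rho)=\dd(R_v(\sigma,\rho)).
\]
Since $\dd_v$ is a multiple of $\min_\pm|\sigma_v\pm\rho_v|$, it satisfies the triangle inequality. The following is proved in Section \ref{sec:droplet}.

\begin{lem}\label{lem:droplet}
Let $k$ be large and $\beta_0$ close to $\beta_c$. There are constants $a\in(0,\beta_0/10)$ and $c_1>0$ with the following property. Let $\beta\in[\beta_0,\beta_c)$, $M=(c_1/\eps)^d$, $N\ge N_0(\beta)$ and $L\ge L_0(\beta)$. For every nonempty connected $V$ with $|V|\le M$, there is a set $\mathcal R_V$ of pairs $(J,\sigma)$ such that:
\begin{enumerate}
\item $\PP(\mathcal R_V^c)\le4\exp(-cN|V|^{1-2/d})$.
\item If $(J,\sigma)$ and $(J,\rho)$ are both in $\mathcal R_V$, it cannot happen that $\dd_v(\sigma,\rho)\ge a$ on $V$ and $\dd_v(\sigma,\rho)\le2a$ on $\partial V$.
\end{enumerate}
\end{lem}

We may assume that $M\ge2$. Let $t_*=\exp(c_2NM^{1-2/d})$, where $c_2$ is a small constant. All error terms below vanish as $N\to\infty$, uniformly in $L$.

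\emph{Reduction to a box.} Let $B$ be the set of sites within $j=\lceil Nt_*\rceil$ adjacency steps of the origin, so that $|B|\le C(Nt_*)^d$. Let $\tilde\sigma(t)$ be the dynamics started from $\sigma$ in which the spins outside $B$ are frozen. It preserves $G$, so $(J,\tilde\sigma(t))$ has law $\PP$ for every $t$.

By \eqref{eq:inj} and a union bound, with probability $1-o(1)$ all terms that involve $B$ satisfy $\|J_u\|\le N^{3/4}$. We work on this event. The drift at a site of $B$ is then bounded by $CN^{3/4}$, and it is $CN^{1/4}$-Lipschitz in the spins at that site and the adjacent ones.

Realize the noise at each site as a Brownian motion on $SO(N)$ acting on the spin, and use the same noise for $\sigma(t)$ and $\tilde\sigma(t)$. Rotations preserve distances, so for $v\in B$,
\[
|\sigma_v(t)-\tilde\sigma_v(t)|\le CN^{1/4}\int_0^t\max_w|\sigma_w(s)-\tilde\sigma_w(s)|\,ds ,
\]
where $w$ ranges over $v$ and its adjacent sites. Iterating $j$ times gives, for $t\le2t_*$,
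\begin{equation}\label{eq:speed}
|\sigma_0(t)-\tilde\sigma_0(t)|\le2\sqrt N\,(CN^{1/4}t)^j/j!=o(1).
\end{equation}

\emph{No large droplet forms.} Write $\rho^i=\tilde\sigma(i/N)$ for $0\le i\le j$. Over a time step of length $1/N$, the overlap of a spin with its value at the start of the step has drift at most $CN^{1/4}$. Its martingale part has quadratic variation at most $2/N^2$. By a union bound, with probability $1-o(1)$,
\begin{equation}\label{eq:steps}
\dd_v(\rho^i,\rho^{i+1})\le a/2\qquad\text{for all $v$ and all }i<j .
\end{equation}

The number of connected sets of size at most $M$ that contain a given site does not depend on $N$. So if $c_2$ is small, Part (1) of Lemma \ref{lem:droplet} and a union bound give, with probability $1-o(1)$,
\begin{equation}\label{eq:regular}
(J,\rho^i)\in\mathcal R_V\quad\text{for all $i\le j$ and all connected $V\subset B$ with }\frac M{2|P|^2}\le|V|\le M .
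\end{equation}

Let $\mathcal B_i=\{v:\dd_v(\sigma,\rho^i)>3a/2\}$. These sets are contained in $B$, and $\mathcal B_0$ is empty. Pass from $\mathcal B_i$ to $\mathcal B_{i+1}$ by changing the sites of their symmetric difference one at a time. By \eqref{eq:steps}, every intermediate set $\mathcal B$ satisfies
\[
\dd_v(\sigma,\rho^i)\ge a\quad\text{for }v\in\mathcal B,\qquad\dd_v(\sigma,\rho^i)\le2a\quad\text{for }v\notin\mathcal B .
\]
By \eqref{eq:regular} and Part (2) of Lemma \ref{lem:droplet}, $\mathcal B$ has no connected component of size between $M/(2|P|^2)$ and $M$. Adding one site merges at most $|P|^2$ components. By induction, all components of all these sets have size at most $M$. In particular this holds for $\mathcal B_j$.

\emph{Conclusion.} With probability $1-o(1)$, both $(J,\sigma)$ and $(J,\rho^j)$ belong to $\mathcal R_V$ for every connected $V\ni0$ with $|V|\le M$. Then no component of $\mathcal B_j$ contains the origin. Hence
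\[
|R_0(\sigma,\rho^j)|\ge1-\frac{(3a/2)^2}{n\beta^2}\ge\frac34 .
\]
By \eqref{eq:speed}, $\Cor(t_*)\ge\Cor(j/N)\ge1/2>\eta$ for large $N$. Since $M^{1-2/d}=(c_1/\eps)^{d-2}$, the proof is complete. \qed

\subsection{Proof of Lemma \ref{lem:droplet}}\label{sec:droplet}

The numbers $|P|$ and $c_0$ do not depend on $k$. The equations $\psi(q_c)=\psi'(q_c)=0$ at $\beta_c$ give
\[
n(1-q_c)\big(-q_c-\log(1-q_c)\big)=q_c^2 .
\]
As $k\to\infty$ this forces $q_c\to1$ and then $n(1-q_c)\to0$. Therefore $q_c^n\to1$ and $\beta_c\to\infty$. For large $k$ and $\beta$ close to $\beta_c$ we thus have
\begin{equation}\label{eq:qb}
\beta^2(1-q_\beta^n)\le n\beta^2(1-q_\beta)=q_\beta^{2-n}\in[1,2].
\end{equation}
Fix $\delta>0$ so that $\dd(r)\le2$ whenever $|r-q_\beta|\le\delta$.

Let $T$ be the set of terms that involve $V$. Then $T^+=V\cup\partial V$, $\omega_T=1$ on $V$, and $|T|\le|P||V|$. For $L$ large, the isoperimetric inequality gives $|\partial V|\ge c|V|^{1-1/d}$. Let
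\[
A=\{r:\dd(r(v))\ge a-2\text{ on }V,\quad\dd(r(v))\le2a+2\text{ on }\partial V\}.
\]
We claim that, for a suitable choice of the constants,
\begin{equation}\label{eq:claim}
\sup_{r\in A}\Psi_T(|r|)\le\Psi_T(q_\beta)-7|\partial V| .
\end{equation}

Let $r\in A$ and $q=|r|$, and expand $\Psi_T(q)-\Psi_T(q_\beta)$ using \eqref{eq:AMGM}. By \eqref{eq:qb}, a site $w\in\partial V$ contributes
\[
\omega_T(w)\beta^2\big(q(w)^n-q_\beta^n\big)+q(w)-q_\beta+\log\frac{1-q(w)}{1-q_\beta}\le3+2\log(2a+2).
\]
A site $v\in V$ contributes $\psi(q(v))-\psi(q_\beta)$, which is always at most $\beta_c^2\eps$. Suppose in addition that $q(v)^n\ge1/2$, and put $x=\dd(q(v))^2\ge(a-2)^2$. Then $\beta^2(1-q(v)^n)\ge x/2$. For $a\ge7$, \eqref{eq:qb} gives
\[
\psi(q(v))-\psi(q_\beta)\le2-x/2+\log x\le-(a-2)^2/4 .
\]

Each $w\in\partial V$ shares a term $u\in T$ with some $v\in V$. If $\beta^2\ge4(2a+2)^2$, then $q(w)^n\ge3/4$. So either $v$ contributes at most $-(a-2)^2/4$, or $q(v)^n<1/2$, and then $D_u(q)\ge c_0/50$ by \eqref{eq:tension}. Each site $v$ and each term $u$ is charged in this way by at most $|P|^2$ sites $w$. Altogether,
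\[
\Psi_T(q)-\Psi_T(q_\beta)\le\beta_c^2\eps|V|+\Big[3+2\log(2a+2)-\frac1{|P|^2}\min\Big(\frac{(a-2)^2}4,\frac{c_0\beta^2}{50}\Big)\Big]|\partial V| .
\]
Choose $a$ large, and then $k$ large, so that the bracket is at most $-8$ and $\beta_0>10a$. Finally choose $c_1$ so that $\beta_c^2\eps|V|\le|\partial V|$ whenever $|V|\le M$. This proves \eqref{eq:claim}.

Let $\mathcal R_V$ be the set of pairs $(J,\sigma)$ for which
\[
\frac1N\log Z_T(\sigma,A)\le\frac12\Psi_T(q_\beta)-\frac52|\partial V|,\qquad
\frac1N\log Z_T(\sigma,A_\delta)\ge\frac12\Psi_T(q_\beta)-2|\partial V| .
\]
By Proposition \ref{prop:FP}, \eqref{eq:qb} and \eqref{eq:claim}, the expectations of the left-hand sides satisfy these inequalities with a margin of $|\partial V|/2$ once $N$ is large. Only finitely many sets $V$ occur up to translation, so one $N_0(\beta)$ serves for all of them. By \eqref{eq:conc},
\[
\PP(\mathcal R_V^c)\le4\exp\Big(-\frac{N|\partial V|^2}{8\beta^2|T|}\Big)\le4\exp\big(-cN|V|^{1-2/d}\big),
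\]
which is Part (1).

For Part (2), suppose that $\dd_v(\sigma,\rho)\ge a$ on $V$ and $\dd_v(\sigma,\rho)\le2a$ on $\partial V$. By the triangle inequality, any configuration whose overlap with $\rho$ lies in $A_\delta$ has its overlap with $\sigma$ in $A$. Hence $Z_T(\rho,A_\delta)\le Z_T(\sigma,A)$. This is impossible if both pairs belong to $\mathcal R_V$. \qed

\end{document}
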